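\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[letterpaper,top=1in,bottom=1in,left=1.2in,right=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bone}{\mathbf{1}}
\newcommand{\F}{\mathsf{F}}
\newcommand{\slp}{\mathfrak{s}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Activated Random Walk Is Explosive above the\\ Critical Density in Every Dimension}
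\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the avalanche that one active particle sets off among sleeping particles, for activated random walk on $\ZZ^d$ with simple symmetric jumps. For every dimension and sleep rate, we prove that in an ergodic configuration of supercritical density the avalanche has a positive probability of never stopping. Consequently, any positive fraction of active particles keeps such a system active almost surely. This settles a conjecture of Rolla that was known only in dimension one. We also show that stationarity is unnecessary: the same threshold governs every bounded deterministic configuration that has a density. The proof has parallels with the approach of \cite{GY} to default cascades. The avalanche is a minimal solution, it can stop only at a local obstruction defined from the inputs alone, and a percolation argument shows that such obstructions are rare.
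\end{abstract}

\section{Introduction}\label{sec:intro}
Snow slopes, power grids and interbank networks can remain at rest while carrying a load that they could not bear once disturbed. A basic question is whether the load alone decides if a local disturbance can engulf such a system. Activated random walk (ARW) is a standard model for this question. Active particles perform simple random walks on $\ZZ^d$ at rate $1$. A particle that is alone falls asleep at rate $\lambda$, and it wakes when another particle arrives. If all particles start active, their density determines whether activity persists \cite{RSZ}. Rolla conjectured that the same critical density applies when almost all of them start asleep; see \cite{Rolla,FHJMRR}. In this paper, we prove the conjecture in every dimension.

Fix $d\ge1$ and $\lambda\in(0,\infty)$. Each site $x$ carries a \emph{stack} consisting of \emph{jump instructions} $(Y_x(k))_{k\ge1}$, uniform among the neighbors of $x$, and \emph{marks} $(\sigma_x(k))_{k\ge0}$, Bernoulli with mean $\lambda/(1+\lambda)$. All these variables are independent. An \emph{odometer} is a function $w:\ZZ^d\to\NN=\{0,1,\dots\}$, which counts the jumps out of each site. Given particle counts $\zeta:V\to\ZZ$ on a set $V\subset\ZZ^d$ and a set $S$ of initially sleeping sites, we consider the system
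\begin{equation}\label{eq:main}
\begin{aligned}
&\zeta(x)+\F w(x)\le\sigma^S_x(w(x)),\qquad x\in V,\\
&\F w(x):=\sum_{y\sim x}\#\{1\le k\le w(y):Y_y(k)=x\}-w(x),\qquad
\sigma^S_x(k):=\sigma_x(k)\vee\bone_{\{k=0,\ x\in S\}}.
\end{aligned}
\end{equation}
The left side of the inequality is the number of particles at $x$ after the jumps. The mark $\sigma_x(k)$ tells whether a lone particle at $x$ falls asleep when $k$ jumps have been made from $x$. We allow negative counts.

\begin{definition}
An odometer satisfying \eqref{eq:main} is a \emph{supersolution for $(\zeta,S)$ on $V$}. For finite $V$, the pointwise smallest supersolution is the \emph{minimal solution} $u_V[\zeta,S]$; it exists by Proposition~\ref{prop:min}. We put $u_\infty[\zeta,S]:=\sup_Vu_V[\zeta,S]$, and we omit $S$ when it is empty.

An \emph{ARW configuration} is a map $\eta:\ZZ^d\to\NN\cup\{\slp\}$. Here $\slp$ denotes one sleeping particle, $|\slp|:=1$, and integers count active particles. We say that $\eta$ \emph{explodes} if $u_\infty[|\eta|,\{\eta=\slp\}]\equiv\infty$, and that it \emph{fixates} if this function is finite everywhere.
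\end{definition}

\begin{remark}\label{rem:sitewise}
The minimal solution is the jump odometer of the usual site-wise construction, as we check in Appendix~\ref{sec:app}. Our definitions are therefore the standard ones. See \cite{RS,Rolla} for their relation to the continuous-time process.
\end{remark}

Random initial configurations are always taken independent of the stacks. We use the following known result.

\begin{theorem}[Rolla, Sidoravicius and Zindy \cite{RSZ}]\label{thm:RSZ}
There is $\rho_c=\rho_c(d,\lambda)$ such that a stationary ergodic configuration of active particles with mean $\rho$ almost surely fixates if $\rho<\rho_c$, and almost surely explodes if $\rho>\rho_c$.
\end{theorem}

It is also known that $0<\rho_c<1$ \cite{StT,AFG}. Putting particles to sleep lowers the minimal solution, so the subcritical half of Theorem~\ref{thm:RSZ} extends at once to configurations with sleeping particles. The supercritical half does not.

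\begin{example}\label{ex:sleep}
The configuration $\eta\equiv\slp$ has density $1>\rho_c$, and nothing moves. If we wake the particle at the origin, then on the event $\{\sigma_0(0)=1\}$ still nothing moves.
\end{example}

Rolla's conjecture asserts that these are the only kinds of obstacle. It answers the following two questions affirmatively:
\begin{itemize}
\item Does a supercritical configuration explode if an arbitrarily small fraction of its particles is active?
\item Can a single active particle make it explode?
\end{itemize}

\begin{theorem}[Explosivity]\label{thm:1}
Let $d\ge1$ and $\lambda\in(0,\infty)$. Let $\eta$ be a stationary ergodic ARW configuration with $\EE|\eta(0)|\in(\rho_c,\infty]$.
\begin{enumerate}[label=(\alph*)]
\item If the origin holds an active particle with positive probability, then $\eta$ explodes almost surely.
\item For almost every $\eta$, waking any one sleeping particle, or adding one active particle anywhere, gives a configuration that explodes with positive probability.
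\end{enumerate}
\end{theorem}

We deduce this from a statement about individual configurations.

\begin{definition}
A function $\zeta:\ZZ^d\to\NN$ \emph{has density} $\rho$ if it is bounded and, for every axis-parallel cube $Q\subset\RR^d$,
\[
\lim_{R\to\infty}R^{-d}\sum_{x\in RQ\cap\ZZ^d}\zeta(x)=\rho\operatorname{vol}(Q).
\]
\end{definition}

\begin{theorem}[Deterministic Configurations]\label{thm:2}
Let $\eta$ be a deterministic ARW configuration.
\begin{enumerate}[label=(\alph*)]
\item If $|\eta|\le\zeta$ for some $\zeta$ of density less than $\rho_c$, then $\eta$ fixates almost surely.
\item Suppose that $|\eta|\ge\zeta$ for some $\zeta$ of density greater than $\rho_c$. For every $m\ge1$ and all large $R$, waking all particles within distance $R$ of the origin gives a configuration that explodes with probability at least $1-R^{-m}$.
\item Under the assumption of (b), if $\eta$ has an active particle, then it explodes with positive probability.
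\end{enumerate}
\end{theorem}

The main difficulty is geometric. On $\ZZ$, a finite avalanche visits an interval. For $d\ge2$ it visits a random set of unknown shape, which may wind around the dense parts of the configuration and leave them asleep. The density of $\eta$ says nothing about the density inside such a set.

We never describe this set. Instead, we touch the odometer from below with a paraboloid. Away from the vertex of the paraboloid, a sleeping site near the touching point would force the odometer to have a corner. This is impossible, because a site retains at most one particle. Hence the neighborhood of the touching point is awake. If the odometer is too low, that neighborhood is what we call a \emph{trap}. Being a trap is a local property of the inputs, and it does not refer to the avalanche. Most of the work goes into showing that, above $\rho_c$, the probability of a trap is summable over dyadic scales.

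We review earlier work next. Section~\ref{sec:prelim} fixes notation and states three elementary estimates. Sections~\ref{sec:min} and~\ref{sec:transport} develop two operations on supersolutions. Section~\ref{sec:criterion} proves Theorem~\ref{thm:2}(a). Sections~\ref{sec:anchors} and~\ref{sec:traps} bound the probability of a trap, and Section~\ref{sec:growth} completes the proofs of Theorems~\ref{thm:1} and~\ref{thm:2}. Section~\ref{sec:discussion} lists open questions. The Appendix contains the routine proofs.

\subsection{Related literature.}
The rigorous study of the phase transition in ARW goes back to \cite{RS}, and \cite{Rolla,LS} survey the main conjectures. The theory is most complete on $\ZZ$. There, Hoffman, Johnson and Junge \cite{HJJ} identified $\rho_c$ with the critical densities of several finite-volume models; see also \cite{For,HJJM,JJM}. The closest results to ours are also one-dimensional. Brown, Hoffman and Son \cite{BHS} proved explosivity for i.i.d.\ configurations on $\ZZ$. Forien, Hoffman, Johnson, Meisel, Richey and Rolla \cite{FHJMRR} proved it for ergodic ones, which is the case $d=1$ of Theorem~\ref{thm:1}. We know of no earlier explosivity result for $d\ge2$ that reaches $\rho_c$. The analogous statement fails for the abelian sandpile: Fey, Levine and Peres \cite{FLP} found non-explosive backgrounds that are denser than explosive ones.

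Our strategy has parallels with the work of Guo and Yan \cite{GY} on default cascades in infinite networks. They identify the cascade with a minimal solution and trace each default back through a tree of \emph{fragile} vertices. Fragility is defined from the inputs alone, so percolation estimates apply to it although the cascade has long-range dependence. Our traps are also defined from the inputs alone, but for balls rather than vertices, and with the opposite aim. Fragile vertices are the places where a cascade can pass, whereas traps are the places where it can stop.

Several other ingredients have precedents. The comparison with supersolutions is the least action principle, in the strong form of \cite{FLP,HJJ}. Our transport lemma extends the embedding argument of \cite{RSZ} and the coupling of \cite{LevL} by allowing negative counts. Its error estimate is in the spirit of internal DLA \cite{LBG}. Touching by paraboloids comes from homogenization \cite{CSW} and was applied to sandpiles in \cite{PS,BR}. Gluing radial supersolutions around sparse favorable regions is an idea of Dirr, Dondl and Scheutzow \cite{DDS} for interfaces in random media. Multiscale renormalization was applied to ARW in \cite{SiT}.

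The contribution of this paper is thus to remove the restriction $d=1$ from \cite{BHS,FHJMRR}, and to replace stationarity by the existence of a density. We treat only simple symmetric jumps, and we make no claim at the density $\rho_c$ itself.

\section{Preliminaries and Notations}\label{sec:prelim}
\subsection{Elementary notations}
For $V\subset\ZZ^d$, let $\partial V$ be its outer boundary and let $\bar V:=V\cup\partial V$. The system \eqref{eq:main} involves only the odometer and the stacks on $\bar V$. We write $B_r(x):=\{y\in\ZZ^d:|y-x|\le r\}$ and $B_r:=B_r(0)$. An \emph{$r$-net} of $B_R$ is a set of sites $z\in B_R$ such that the balls $B_r(z)$ cover $B_R$. For $1\le r\le R$, we always choose one with at most $C(R/r)^d$ points. The constants $c,C>0$ depend only on $d$. We put
\[
\Delta f(x):=\frac1{2d}\sum_{y\sim x}f(y)-f(x),\qquad \eps_L:=\exp(-L^{1/5}),\qquad c_1:=\frac1{1024d^2}.
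\]
Note that $\Delta|\cdot-z|^2=1$. For $\rho\in[0,2]$, the \emph{reference configuration} is $\eta^\rho(x):=\lfloor\rho+\omega_x\rfloor$, where the $\omega_x$ are i.i.d.\ uniform on $[0,1)$. It has mean $\rho$, takes values in $\{0,1,2\}$, and is non-decreasing in $\rho$.

A bounded stationary ergodic $\zeta$ almost surely has density $\EE\zeta(0)$. Indeed, the pointwise ergodic theorem \cite[Chapter 6]{Kre} applies to the dilates of a box with a corner at the origin. Inclusion--exclusion then covers all rational cubes, and approximation covers the rest.

\subsection{Runs and shifted stacks}
To \emph{topple} $x$ is to increase the odometer at $x$ by one. A \emph{run} on a finite set $V$ is a sequence of odometers $w_0=0,w_1,\dots$, in which each step topples at most one site of $\bar V$. The site may depend on the jump instructions already used and on any randomness independent of all jump instructions.

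The \emph{stacks shifted by} an odometer $U$ are $Y_x(U(x)+\cdot)$ and $\sigma_x(U(x)+\cdot)$. For any odometer $w$, the definitions give
\begin{equation}\label{eq:shift}
\begin{aligned}
&U+w\text{ is a supersolution for }\zeta\\
&\qquad\iff w\text{ is a supersolution for }\zeta+\F U\text{ with the shifted stacks}.
\end{aligned}
\end{equation}
Suppose that $U$ is the final value of an almost surely finite run that ignores the marks. Then the shifted stacks have not been inspected, so they have the original law and are independent of $(U,\F U)$.

The next lemma says that $\F$ is close to $\Delta$ along any run.

\begin{lemma}\label{lem:noise}
Let $L$ be large, and let $V$ lie in a ball of radius $L$. Given a run on $V$ and $\rho\in[0,2]$, each of the following holds with probability at least $1-\eps_L$.
\begin{enumerate}[label=(\alph*)]
\item For every $n$ with $\max w_n\le L^{9/4}$, there is a function $M_n$ with $|M_n|\le L^{7/4}$ and $\F w_n=\Delta(w_n+M_n)$ on $V$.
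\item There is a function $N$ with $|N|\le L^{7/4}$ and $\eta^\rho=\rho+\Delta N$ on $V$.
\end{enumerate}
\end{lemma}

\subsection{Deterministic estimates}
\begin{lemma}\label{lem:density}
Let $\zeta$ have density $\rho$, and let $\theta>0$. For all large $R$, there is a function $N$ with $|N|\le\theta R^2$ and $|\zeta-\rho-\Delta N|\le\theta$ on $B_R$.
\end{lemma}

Part (b) of the following lemma is the statement that excludes corners.

\begin{lemma}\label{lem:det}
Let $u,M:\ZZ^d\to\RR$ with $|M|\le m$, and let $x\in\ZZ^d$.
\begin{enumerate}[label=(\alph*)]
\item If $r\ge1$, $u\ge0$, and $|\Delta(u+M)|\le2$ on $B_{2r}(x)$, then $\max_{B_r(x)}u\le C(u(x)+r^2+m)$.
\item Let $A$ be affine with $r:=|\nabla A|/(64d)\ge1$. Suppose that $\Delta(u+M)\le1$ and $\Delta P\ge-1$ on $B_r(x)$, and that $u\ge P+A^+$ on $\partial B_r(x)$. Then
\[
u(x)-P(x)\ge2c_1|\nabla A|^2-A(x)^--2m.
\]
\end{enumerate}
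\end{lemma}

These three lemmas are proved in Appendix~\ref{sec:app}.

\section{Main Results and Proofs}\label{sec:main}
We work throughout on the almost sure event that every direction occurs infinitely often in every stack.

\subsection{Minimal solutions and gluing}\label{sec:min}
\begin{proposition}[Existence of the minimal solution]\label{prop:min}
Let $V$ be finite. Start from $w=0$, and topple sites of $V$ at which \eqref{eq:main} fails, one at a time. This procedure terminates, and its final value is $u_V[\zeta,S]$. The minimal solution is non-decreasing in $V$ and $\zeta$, and non-increasing in $S$. Moreover, $u_\infty[\zeta,S]$ is either identically infinite or a supersolution on $\ZZ^d$.
\end{proposition}
\begin{proof}
The count at $x\in V$ never falls below $\zeta(x)\wedge0$, and the total count in $V$ never increases. Hence the counts in $V$ stay bounded. If the procedure did not terminate, some site toppled infinitely often would have a neighbor $y$ toppled finitely often, and $y$ would receive infinitely many particles. Then either the count at $y\in V$ or the number of particles leaving $V$ would be unbounded. Both are impossible.

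Let $w'$ be any supersolution on $V$, and suppose that the current odometer satisfies $w\le w'$. If $x\in V$ and $w(x)=w'(x)$, then $\F w(x)\le\F w'(x)$. So \eqref{eq:main} holds at $x$, and $x$ is not toppled next. By induction the final odometer is at most $w'$. This proves minimality, and the monotonicity statements follow from it.

If $u_\infty(x)=\infty$, each neighbor of $x$ receives arbitrarily many particles and keeps at most one. Hence $u_\infty\equiv\infty$. Otherwise $u_V$ eventually equals $u_\infty$ on every finite set, so $u_\infty$ satisfies \eqref{eq:main} everywhere.
\end{proof}

\begin{lemma}\label{lem:apriori}
Let $0\le\zeta\le k$, let $L$ be large depending on $k$, and let $V\subset B_L$. For any $S$, with probability at least $1-\eps_L$ there is $M$ with
\[
|M|\le L^{7/4}\qquad\text{and}\qquad -k\le\Delta(u_V[\zeta,S]+M)\le1\quad\text{on }V.
\]
\end{lemma}
\begin{proof}
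Apply Lemma~\ref{lem:noise}(a) to the run of Proposition~\ref{prop:min}. The counts stay non-negative, so $\F w_n\ge-k$ on $V$. As long as $\max w_n\le L^{9/4}$, the function $w_n+M_n+k|\cdot|^2$ is therefore subharmonic on $V$. The maximum principle gives $w_n\le k(L+1)^2+2L^{7/4}\le L^{9/4}-1$. By induction, the restriction on $\max w_n$ holds throughout the run. At its end, $\F w_n\le1$ on $V$.
\end{proof}

\begin{lemma}[Gluing]\label{lem:glue}
Let $w_i$ be a supersolution for $\zeta$ on $V_i$, for each $i$ in some index set, and let $V\subset\bigcup_i\bar V_i$. Suppose that whenever $x\in V\cap\partial V_i$, there is $j$ with $x\in\bar V_j$ and $w_j(x)<w_i(x)$. Then $w(x):=\min\{w_i(x):x\in\bar V_i\}$ is a supersolution for $\zeta$ on $V$.
\end{lemma}
\begin{proof}
Let $x\in V$, and let $i$ attain the minimum at $x$. The hypothesis forces $x\in V_i$. Thus $w\le w_i$ at all neighbors of $x$, so $\F w(x)\le\F w_i(x)$. Since $w(x)=w_i(x)$, the inequality \eqref{eq:main} holds at $x$.
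\end{proof}

\subsection{Transport of supersolutions}\label{sec:transport}
To glue local supersolutions, we need them to be high on their boundaries. The next lemma adds a prescribed profile $\varphi$ to a minimal solution, at the cost of $\Delta\varphi$ in the density.

\begin{lemma}[Transport]\label{lem:transport}
Let $L$ be large, let $V$ lie in a ball of radius $L$, and let $L^{7/4}\le a\le L^2$. Let $\varphi:\bar V\to[0,L^2]$ and $\zeta,\zeta':V\to\ZZ$ be deterministic. Suppose that, on $V$,
\[
\zeta'\le\rho'+\Delta N',\qquad \rho'+\Delta\varphi\le\rho,\qquad \rho+\Delta N\le\zeta,
\]
where $|N|,|N'|\le a$ on $\bar V$. Then there are a supersolution $w$ for $\zeta'$ on $V$ and a random odometer $\tilde u$ with the law of $u_V[\zeta]$ such that
\[
\PP\big[\varphi\le w\le\varphi+\tilde u+7a\text{ on }\bar V\big]\ge1-\eps_L.
\]
\end{lemma}
\begin{proof}
Put $\psi:=\varphi+N-N'+2a$. Then $\varphi\le\psi\le\varphi+4a$, and $\zeta'+\Delta\psi\le\zeta$ on $V$. Consider the following run. First topple each $x\in\bar V$ exactly $\lceil\psi(x)\rceil$ times. Then topple sites of $V$ at which $\zeta'+\F w_n>\zeta$, until none remains. The second stage terminates by the argument of Proposition~\ref{prop:min}. Its final value $U$ satisfies $U\ge\varphi$, and $\zeta'+\F U\le\zeta$ on $V$.

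Let $\tilde u$ be the minimal solution for $\zeta$ on $V$ with the stacks shifted by $U$. The run ignores the marks, so $\tilde u$ has the required law. By \eqref{eq:shift}, $w:=U+\tilde u$ is a supersolution for $\zeta'$.

It remains to bound $U$ on the event of Lemma~\ref{lem:noise}(a). During the second stage, let $D_n:=\{x\in V:w_n(x)>\lceil\psi(x)\rceil\}$. A site that has been toppled in this stage keeps a count of at least $\zeta(x)$. As long as $\max w_n\le L^{9/4}$, we therefore have
\[
\Delta(w_n+M_n-\psi)=\F w_n-\Delta\psi\ge\zeta-\zeta'-\Delta\psi\ge0\qquad\text{on }D_n.
\]
On $\partial D_n$ we have $w_n-\psi<1$. The maximum principle gives $w_n\le\psi+1+2L^{7/4}\le\varphi+7a\le8L^2$. By induction, this bound holds until the end of the run.
\end{proof}

\begin{corollary}\label{cor:transport}
Let $L,V,a,\varphi$ be as in Lemma~\ref{lem:transport}, with $\rho'+\Delta\varphi\le\rho$ on $V$ and $\rho\in[0,2]$. Let $\zeta'$ either be as in that lemma or equal $\eta^{\rho'}$. For $D\subset\bar V$ and $h\ge0$, with probability at least
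\[
\PP\Big[\max_Du_V[\eta^\rho]\le h\Big]-3\eps_L
\]
there is a supersolution $w$ for $\zeta'$ on $V$ with $w\ge\varphi$ on $\bar V$ and $w\le\varphi+h+7a$ on $D$.
\end{corollary}
\begin{proof}
Let $\zeta$ be an independent copy of $\eta^\rho$. By Lemma~\ref{lem:noise}(b), the pair $(\zeta,\zeta')$ satisfies the hypotheses of Lemma~\ref{lem:transport} except with probability $2\eps_L$. Apply that lemma conditionally on the pair.
\end{proof}

\subsection{A finite-size criterion for fixation}\label{sec:criterion}
Define
\[
p(L,\rho,h):=\PP\big[\max u_{B_L}[\eta^\rho]>h\big].
\]

\begin{lemma}\label{lem:flat}
If $0\le\rho<\rho_c$ and $\gamma>0$, then $p(L,\rho,\gamma L^2)\to0$ as $L\to\infty$.
\end{lemma}
\begin{proof}
Let $u:=u_{B_{2L}}[\eta^\rho]\ge u_{B_L}[\eta^\rho]$, and fix $\delta\in(0,1/2)$. By Theorem~\ref{thm:RSZ}, $u_\infty[\eta^\rho]$ is finite and stationary. So, with probability tending to one, $u\le L$ at all points of a $\delta L$-net of $B_L$. Lemmas~\ref{lem:apriori} and~\ref{lem:det}(a) then give $\max_{B_L}u\le C\delta^2L^2$ with probability tending to one. Take $\delta$ small.
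\end{proof}

If there is no low supersolution, we may try again higher in the stacks.

\begin{lemma}\label{lem:retry}
For large $L$ and $15L^{7/4}\le h\le L^2$, we have $p(L,\rho,3h)\le p(L,\rho,h)^2+5\eps_L$.
\end{lemma}
\begin{proof}
Let $H:=\lfloor h\rfloor+1$. Let $\mathcal G$ be generated by $\eta^\rho$, the instructions $Y_x(k)$ with $k\le H$, and the marks $\sigma_x(k)$ with $k<H$. The event $\{\max u_{B_L}[\eta^\rho]>h\}$ says that no supersolution is bounded by $H-1$, so it belongs to $\mathcal G$.

Let $U:=H$ on $\bar B_L$. Then $\zeta':=\eta^\rho+\F U$ is $\mathcal G$-measurable, and the shifted stacks on $\bar B_L$ are independent of $\mathcal G$. By Lemma~\ref{lem:noise}, except with probability $2\eps_L$, we have $\zeta'=\rho+\Delta N'$ on $B_L$ with $|N'|\le2L^{7/4}$. In that case, apply Corollary~\ref{cor:transport} conditionally on $\mathcal G$, with $\varphi=0$. With probability at least $1-p(L,\rho,h)-3\eps_L$, it gives a supersolution $w\le h+14L^{7/4}$ for $\zeta'$ with the shifted stacks. Then $U+w\le3h$ is a supersolution for $\eta^\rho$.
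\end{proof}

\begin{proposition}\label{prop:criterion}
Put $C_0:=48000$. There is $p_*=p_*(d)>0$ such that the following holds for $\gamma\in(0,1/C_0]$, for $L$ large depending on $\gamma$, and for $\rho\in(C_0\gamma,2]$. If $p(L,\rho,\gamma L^2)\le p_*$, then $u_\infty[\zeta]$ is almost surely finite for every $\zeta$ of density less than $\rho-C_0\gamma$. In particular, $\rho-C_0\gamma\le\rho_c$.
\end{proposition}
\begin{proof}
\noindent\textbf{Step 1.} We first propagate the hypothesis to larger scales. Put
\[
L_j:=16^jL,\quad\gamma_j:=2^{-j}\gamma,\quad h_j:=\gamma_jL_j^2,\quad\rho_0:=\rho,\quad\rho_{j+1}:=\rho_j-4\gamma_j,\quad p_j:=p(L_j,\rho_j,h_j).
\]
Then $\rho_j\ge\rho-8\gamma$ and $h_{j+1}=128h_j$. Also $h_j/L_j^{7/4}=\gamma L^{1/4}\ge45$ when $L$ is large.

Apply Corollary~\ref{cor:transport} on $B_{L_j}(z)$ with $\varphi=4\gamma_j|\cdot-z|^2$ and $a=L_j^{7/4}$. Except with probability $p_j+3\eps_{L_j}$, it gives a supersolution $w_z$ for $\eta^{\rho_{j+1}}$ with $\varphi\le w_z\le\varphi+2h_j$. Thus $w_z\ge4h_j$ on $\partial B_{L_j}(z)$, and $w_z\le3h_j$ on $B_{L_j/2}(z)$.

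Let $z$ range over an $(L_j/2)$-net of $B_{L_{j+1}}$. If all the $w_z$ exist, Lemma~\ref{lem:glue} gives a supersolution on $B_{L_{j+1}}$ that is at most $3h_j\le h_{j+1}/3$ there. Lemma~\ref{lem:retry} now yields
\[
p_{j+1}\le C(p_j+3\eps_{L_j})^2+5\eps_{L_{j+1}}.
\]
Choose $p_*$ with $16Cp_*\le1$. Take $L$ so large that $\eps_{L_j}\le2^{-j}p_*/10$ for all $j$. Induction gives $p_j\le2^{-j}p_*$.

\medskip\noindent\textbf{Step 2.} We now glue one supersolution from each scale. Let $\zeta$ have density less than $\rho-C_0\gamma$. For large $j$, Lemma~\ref{lem:density} gives $\zeta\le\rho-C_0\gamma+\Delta N'$ on $B_{L_j}$, with $|N'|\le\gamma L_j^2$.

Let $\varphi_j(x):=3000\gamma|x|^4/L_j^2$, which is at most $L_j^2$ on $\bar B_{L_j}$. Since $\Delta|x|^4=(2+4/d)|x|^2+1$, we have $\Delta\varphi_j\le21000\gamma$ on $B_{L_j}$. Hence $\rho-C_0\gamma+\Delta\varphi_j\le\rho_j$ there. Apply Corollary~\ref{cor:transport} with $a=\gamma L_j^2$, and then the Borel--Cantelli lemma. Almost surely, for all large $j$, there is a supersolution $w_j$ for $\zeta$ on $B_{L_j}$ with $\varphi_j\le w_j\le\varphi_j+8\gamma L_j^2$. On $\partial B_{L_j}$,
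\[
w_{j+1}\le\Big(\frac{3000}{16}+2048\Big)\gamma L_j^2<3000\gamma L_j^2\le w_j.
\]
Lemma~\ref{lem:glue} gives a finite supersolution on $\ZZ^d$, so $u_\infty[\zeta]<\infty$.

For the last assertion, apply this to $\eta^{\rho'}$ with $0\le\rho'<\rho-C_0\gamma$, and use Theorem~\ref{thm:RSZ}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:2}(a)]
Choose $\rho<\rho_c$ and a small $\gamma>0$ such that the density of $\zeta$ is less than $\rho-C_0\gamma$. Lemma~\ref{lem:flat} and Proposition~\ref{prop:criterion} give $u_\infty[\zeta]<\infty$ almost surely. The claim follows by monotonicity.
\end{proof}

\subsection{Anchors and supercritical odometers}\label{sec:anchors}
We turn to lower bounds. Define
\[
f(L,\rho,\gamma):=\PP\Big[\min_{B_{L/2}}u_{B_L}[\eta^\rho]\le\gamma L^2\Big].
\]
This is non-increasing in $\rho$ and non-decreasing in $\gamma$. The next proof shows that low odometers above $\rho_c$ cannot occur with positive frequency, however small. They would hold down a supersolution at some density above $\rho_c$.

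\begin{proposition}\label{prop:qual}
For every $\rho\in(\rho_c,2]$, there is $\gamma>0$ such that $f(L,\rho,\gamma)\to0$ as $L\to\infty$.
\end{proposition}
\begin{proof}
Put $b:=(\rho-\rho_c)/8\le1/4$ and $\gamma:=s^2$. Here $s\in(0,1/8)$ is chosen in Step 1 and depends only on $b$ and $d$. Suppose that $f(L,\rho,\gamma)$ stays bounded away from zero along a sequence $L\to\infty$. We work along this sequence and write $\ell:=L/2$.

\medskip\noindent\textbf{Step 1.} We construct supersolutions with a deep dip. Let $u:=u_{B_L}[\eta^\rho]$, and suppose that $u(x)\le s^2L^2$ for some $x\in B_{L/2}$. On the event of Lemma~\ref{lem:apriori}, Lemma~\ref{lem:det}(a) gives $u\le Cs^2L^2$ on $B_{2sL}(x)$. Hence the same bound holds on $B_{sL}(z)$ for some $z$ in an $sL$-net of $B_{L/2}$. The net has bounded size, so for one deterministic $z$ this has probability bounded away from zero. Since $B_\ell(z)\subset B_L$, monotonicity and translation invariance give $q>0$ such that, for large $\ell$,
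\[
\PP\Big[\max_{B_{s\ell}}u_{B_\ell}[\eta^\rho]\le Cs^2\ell^2\Big]\ge2q.
\]

Call $z$ an \emph{anchor} if there is a supersolution $w_z^{\rm in}$ for $\eta^{\rho_c+b}$ on $B_\ell(z)$ with
\begin{equation}\label{eq:in}
w_z^{\rm in}\ge b\ell^2\ \text{ on }\partial B_\ell(z),\qquad w_z^{\rm in}<b\ell^2/4\ \text{ on }B_{s\ell}(z).
\end{equation}
Choose $s$ so that $(C+1)s^2<b/8$. Corollary~\ref{cor:transport}, with $\varphi=b|\cdot-z|^2$ and $a=\ell^{7/4}$, shows that $z$ is an anchor with probability at least $q$ for large $\ell$. This event depends only on the inputs in $\bar B_\ell(z)$. It is therefore independent over the points of the grid $3\lceil\ell\rceil\ZZ^d$.

\medskip\noindent\textbf{Step 2.} Around each dip we use a superharmonic profile, which raises the admissible density. For an integer $n\ge20\sqrt d$, to be fixed in Step 3, put
\[
\Psi(t):=\frac b2-\frac b4\Big(\frac s{2t}\Big)^d,\qquad
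\kappa:=\frac b{16}\Big(\frac s2\Big)^dn^{-d-2},\qquad
\delta:=\Psi(n)-\Psi(n/2).
\]
On $[s/2,\infty)$, the function $\Psi$ is increasing with values in $[b/4,b/2]$. Hence $0<\delta\le b/4$.

Let $W_z:=B_{n\ell}(z)\setminus B_{s\ell}(z)$ and $\varphi_z(x):=\ell^2\Psi(|x-z|/\ell)$. The Euclidean Laplacian of $|x|^{-d}$ is $2d|x|^{-d-2}$. By Taylor's formula, uniformly on $W_z$ as $\ell\to\infty$,
\[
\Delta\varphi_z(x)=-\frac b4\Big(\frac s2\Big)^d\Big(\frac{|x-z|}\ell\Big)^{-d-2}+o(1)\le-2\kappa.
\]
Assume that $\kappa<\rho_c$. By Lemma~\ref{lem:flat}, $\ell^{-2}\max u_{W_z}[\eta^{\rho_c-\kappa}]\to0$ in probability. Apply Corollary~\ref{cor:transport} at scale $n\ell$, with $a=(n\ell)^{7/4}$. With probability tending to one, it gives a supersolution $w_z^{\rm out}$ for $\eta^{\rho_c+\kappa}$ on $W_z$ with
\begin{equation}\label{eq:out}
\varphi_z\le w_z^{\rm out}<\varphi_z+\delta\ell^2\qquad\text{on }\bar W_z.
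\end{equation}

\medskip\noindent\textbf{Step 3.} We now glue. Put $K:=n^{d+2}$, and consider only the grid points in $B_{2K\ell}$. There are at most $CK^d$ of them. Each $x\in B_{K\ell}$ lies within distance $n\ell/4$ of a grid point, which in turn has at least $n/20$ grid points within distance $n\ell/4$. So, except with probability $CK^d(1-q)^{n/20}$, every $x\in B_{K\ell}$ has an anchor within distance $n\ell/2$.

Since $q$ does not depend on $n$, we can fix $n$ so large that
\begin{equation}\label{eq:n}
CK^d(1-q)^{n/20}\le p_*/2,\qquad C_0K^{-2}<\kappa<\rho_c.
\end{equation}
For large $\ell$, with probability at least $1-p_*$, the anchors are dense in this sense and all the functions in \eqref{eq:out} exist. On this event, consider $w_z^{\rm in}$ and $w_z^{\rm out}$ for all anchors $z$. Since $\kappa\le b$, all are supersolutions for $\eta^{\rho_c+\kappa}$.

At every $x\in B_{K\ell}$, one of these functions is less than $\Psi(n)\ell^2$. Indeed, take an anchor $z'$ within distance $n\ell/2$ of $x$. Use \eqref{eq:in} if $x\in B_{s\ell}(z')$, and \eqref{eq:out} otherwise. We can now check the hypothesis of Lemma~\ref{lem:glue} on $B_{K\ell}$:
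\begin{itemize}
\item On $\partial B_\ell(z)$, we have $w_z^{\rm out}<3b\ell^2/4<w_z^{\rm in}$.
\item On $\partial W_z\cap B_{s\ell}(z)$, we have $w_z^{\rm in}<b\ell^2/4\le w_z^{\rm out}$.
\item On the rest of $\partial W_z$, we have $w_z^{\rm out}\ge\Psi(n)\ell^2$, so another function is smaller.
\end{itemize}
We obtain a supersolution on $B_{K\ell}$ that is at most $\ell^2$ there. Hence
\[
p\big(K\ell,\rho_c+\kappa,K^{-2}(K\ell)^2\big)\le p_*
\]
for arbitrarily large $\ell$. Proposition~\ref{prop:criterion} gives $\kappa\le C_0K^{-2}$, which contradicts \eqref{eq:n}.
\end{proof}

\subsection{Traps and trees of traps}\label{sec:traps}
An avalanche has to pass through every scale, so Proposition~\ref{prop:qual} needs a summable rate. We obtain one from the following local event, which is our counterpart of fragility in \cite{GY}.

\begin{definition}
Fix scales $1\le L\le R$, a number $b>0$ and a point $z\in\RR^d$. A site $y$ is a \emph{$(b,z)$-trap} for $\zeta$ if there is a supersolution $w$ for $(\zeta,\emptyset)$ on $B_L(y)$ with the following property: the minimum of $w+b|\cdot-z|^2$ over $\bar B_L(y)$ is at most $R^2$ and is attained in $B_{L/2}(y)$.
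\end{definition}

This event depends only on $\zeta$ and the stacks in $\bar B_L(y)$.

\begin{lemma}\label{lem:trap}
Let $R$ be large, $\gamma\in(0,1]$ and $\rho\in[0,2]$. Suppose that $a:=\gamma L^2/42\ge R^{7/4}$. If $\zeta$ is deterministic and $\zeta\ge\rho+b+\Delta N$ on $B_L(y)$ with $|N|\le a$, then
\[
\PP[y\text{ is a $(b,z)$-trap for }\zeta]\le\frac{3R^2}{\gamma L^2}\big(f(L,\rho,\gamma)+3\eps_R\big).
\]
\end{lemma}
\begin{proof}
Write $B:=B_L(y)$ and $h:=\gamma L^2/2$. For $t\in h\ZZ\cap[0,R^2]$, let $\varphi_t:=(t-b|\cdot-z|^2)^+$. There are at most $3R^2/(\gamma L^2)$ such values of $t$. If $y$ is a trap, round the minimum in the definition down to one of them. The supersolution $w$ then satisfies
\begin{equation}\label{eq:floor}
w\ge\varphi_t\ \text{ on }\bar B,\qquad \min_{B_{L/2}(y)}(w-\varphi_t)\le h.
\end{equation}
It suffices to show that, for fixed $t$, such a supersolution exists with probability at most $f(L,\rho,\gamma)+3\eps_R$.

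Let $U:=\lceil\varphi_t\rceil$ on $\bar B$ and $\zeta_1:=\zeta+\F U$. The function $\varphi_t$ is the maximum of two functions whose Laplacian is at least $-b$, so $\Delta\varphi_t\ge-b$. By Lemma~\ref{lem:noise}(a) at scale $R$, except with probability $\eps_R$,
\[
\zeta_1\ge\rho+\Delta N_1\ \text{ on }B,\qquad N_1:=N+(U-\varphi_t)+M,\qquad |N_1|\le3a.
\]
Condition on such a $\zeta_1$. By \eqref{eq:shift} and \eqref{eq:floor}, the minimal solution for $\zeta_1$ with the shifted stacks is at most $h$ somewhere in $B_{L/2}(y)$. This minimal solution has the law of $u_B[\zeta_1]$.

Apply Lemma~\ref{lem:transport} at scale $R$, with $\varphi=0$ and with $(\zeta_1,\eta^\rho,3a)$ in place of $(\zeta,\zeta',a)$. Together with Lemma~\ref{lem:noise}(b), it gives a copy $\tilde u$ of $u_B[\zeta_1]$ such that $u_B[\eta^\rho]\le\tilde u+21a$, except with probability $2\eps_R$. Since $h+21a=\gamma L^2$, we get
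\[
\PP\Big[\min_{B_{L/2}(y)}\tilde u\le h\Big]\le f(L,\rho,\gamma)+2\eps_R.\qedhere
\]
\end{proof}

A low odometer requires two disjoint traps at a smaller scale. Iterating this fact amounts to counting binary trees of traps.

\begin{lemma}\label{lem:two}
Let $R$ be large, $\gamma\in(0,1/20]$, $\gamma'\in(0,1]$ and $0\le\rho\le2-20\gamma$. If $L\le c_1\gamma R$ and $\gamma'L^2\ge42R^{7/4}$, then
\[
f(R,\rho+20\gamma,\gamma)\le\Big[\frac C{\gamma'}\Big(\frac RL\Big)^{d+2}\big(f(L,\rho,\gamma')+\eps_R\big)\Big]^2+\eps_R.
\]
\end{lemma}
\begin{proof}
Put $b:=20\gamma$, $u:=u_{B_R}[\eta^{\rho+b}]$ and $z_\pm:=(\pm R/16,0,\dots,0)$. Suppose that $\min_{B_{R/2}}u\le\gamma R^2$ and that the conclusion of Lemma~\ref{lem:apriori} holds. Let $t_\pm$ be the minimum of $u+b|\cdot-z_\pm|^2$ over $\ZZ^d$, attained at $x_\pm$. Then
\[
t_\pm\le\gamma R^2+b(9R/16)^2<b(11R/16)^2\le R^2,
\]
and hence $|x_\pm|\le3R/4$.

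We show that $x_+$ and $x_-$ are far apart. Let $P_\pm:=t_\pm-b|\cdot-z_\pm|^2$. The function $A:=P_--P_+$ is affine, with $|\nabla A|=5\gamma R$, and
\[
u\ge P_++A^+,\qquad u(x_+)=P_+(x_+),\qquad A(x_-)\ge0.
\]
The last inequality gives $A(x_+)^-\le|\nabla A|\,|x_+-x_-|$. Apply Lemma~\ref{lem:det}(b) at $x_+$; the ball in that lemma lies in $B_R$. We obtain
\[
0\ge2c_1|\nabla A|^2-|\nabla A|\,|x_+-x_-|-2R^{7/4}.
\]
The assumptions imply $2R^{7/4}\le c_1|\nabla A|^2$. Therefore $|x_+-x_-|\ge5c_1\gamma R\ge5L$.

Choose $y_\pm$ in an $(L/2)$-net of $B_{3R/4}$ with $x_\pm\in B_{L/2}(y_\pm)$. The sets $\bar B_L(y_\pm)$ are disjoint and lie in $B_R$. The supersolution $u$ shows that $y_\pm$ is a $(b,z_\pm)$-trap for $\eta^{\rho+b}$. For a fixed pair of net points with these sets disjoint, the two trap events are independent. Bound each of them by Lemmas~\ref{lem:trap} and~\ref{lem:noise}(b), and sum over the at most $C(R/L)^{2d}$ pairs.
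\end{proof}

\begin{proposition}\label{prop:quant}
For every $\rho\in(\rho_c,2]$, there is $\gamma\in(0,1]$ such that $R^mf(R,\rho,\gamma)\to0$ as $R\to\infty$, for every $m$.
\end{proposition}
\begin{proof}
Fix $\rho_0\in(\rho_c,\rho)$. By Proposition~\ref{prop:qual}, we can choose $\gamma\le1/20$ with $\rho_0+40\gamma\le\rho$ and $f(L,\rho_0,\gamma)\to0$. Given $L_0$, put
\[
\gamma_j:=2^{-j}\gamma,\qquad L_{j+1}:=\frac{L_j}{c_1\gamma_{j+1}},\qquad\rho_{j+1}:=\rho_j+20\gamma_{j+1},\qquad f_j:=f(L_j,\rho_j,\gamma_j).
\]
Then $\rho_j\le\rho_0+20\gamma$ and $L_j\ge2^{j^2/2}L_0$. The ratio $L_{j+2}/L_j$ does not depend on $L_0$ and grows only exponentially in $j$. So, if $L_0$ is large, then $\gamma_jL_j^2\ge42L_{j+2}^{7/4}$ for all $j$. Lemma~\ref{lem:two} gives
\[
f_{j+1}\le\Lambda^{j+1}(f_j+\eps_{L_{j+1}})^2+\eps_{L_{j+1}},
\]
where $\Lambda$ depends only on $d$ and $\gamma$.

Let $q_j:=\exp(-T(3/2)^j)$, with $T$ so large that $8\Lambda^{j+1}q_j^{1/2}\le1$ for all $j$. Then take $L_0$ so large that $f_0\le q_0$ and $\eps_{L_j}\le q_j/2$ for all $j$. If $f_j\le q_j$, then $f_{j+1}\le4\Lambda^{j+1}q_j^2+q_{j+1}/2\le q_{j+1}$. Thus $f_j\le q_j$ for all $j$.

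Finally, let $R\in[L_{j+1},L_{j+2}]$. Apply Lemma~\ref{lem:two} once more, with $L=L_j$, $\gamma'=\gamma_j$ and the fixed value $\gamma$. This gives
\[
f(R,\rho,\gamma)\le f(R,\rho_j+20\gamma,\gamma)\le e^{O(j+1)}q_j^2+\eps_R.
\]
Since $\log R=O(j^2)$, the right side decays faster than every power of $R$.
\end{proof}

\subsection{Growth of the avalanche}\label{sec:growth}
We now bring in the sleeping particles. If they all lie outside $B_R$, then with high probability every site of $B_{2R}$ topples.

\begin{proposition}\label{prop:growth}
Let $\zeta$ have density greater than $\rho_c$. There is $b>0$ such that, for every $m$, all large $R$, and every deterministic $S\subset\ZZ^d\setminus B_R$,
\[
\PP\Big[u_{B_{3R}}[\zeta,S](x)>b(4R^2-|x|^2)\text{ for all }x\in B_{2R}\Big]\ge1-R^{-m}.
\]
\end{proposition}
\begin{proof}
\noindent\textbf{Step 1.} We first exclude traps. Choose $\rho\in(\rho_c,2]$ and $b\in(0,1/4]$ such that $\rho+b$ is less than the density of $\zeta$. Take $\gamma$ from Proposition~\ref{prop:quant}, and put $L:=c_1bR/2$. For large $R$, Lemma~\ref{lem:density} gives $\zeta\ge\rho+b+\Delta N$ on $B_{3R}$, with $|N|\le\gamma L^2/42$.

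Let $u:=u_{B_{3R}}[\zeta,S]$, and fix an $(L/2)$-net of $B_{2R}$. Its size is bounded as $R\to\infty$. By Lemma~\ref{lem:trap}, Proposition~\ref{prop:quant} and Lemma~\ref{lem:apriori}, for large $R$ the following hold together with probability at least $1-R^{-m}$:
\begin{enumerate}[label=(\roman*)]
\item no point of the net is a $(b,0)$-trap for $\zeta$;
\item $\Delta(u+M)\le1$ on $B_{3R}$ for some $M$ with $|M|\le(3R)^{7/4}$.
\end{enumerate}
Work on this event. Let $t$ be the minimum of $u+b|\cdot|^2$ over $\ZZ^d$, attained at $x_0$. We must show that $t>4bR^2$. Suppose that $t\le4bR^2$. Then $t\le R^2$ and $x_0\in B_{2R}$. Let $y$ be a net point with $x_0\in B_{L/2}(y)$.

\medskip\noindent\textbf{Step 2.} We find a sleeping site near $x_0$. The thresholds $\sigma_x^S(k)$ and $\sigma_x(k)$ can differ only if $x\in S$ and $k=0$. If $u$ were positive on $S\cap B_L(y)$, it would be a supersolution for $(\zeta,\emptyset)$ on $B_L(y)$. Then $y$ would be a trap, contrary to (i). Hence there is $x_1\in S$ with
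\[
u(x_1)=0,\qquad |x_1-x_0|\le2L,\qquad R<|x_1|\le2R+2L.
\]

\medskip\noindent\textbf{Step 3.} We show that $u$ has a corner at $x_1$. Write
\[
t-b|x|^2=A(x)+P(x),\qquad P(x):=-b|x-x_1|^2.
\]
The function $A$ is affine, with $|\nabla A|=2b|x_1|\ge2bR$. Since $t\ge b|x_0|^2$,
\[
A(x_1)=t-b|x_1|^2\ge-b(|x_1|^2-|x_0|^2)\ge-10bRL=-5c_1b^2R^2.
\]
Moreover, $u\ge(A+P)^+\ge P+A^+$, because $u\ge0$ and $P\le0$. Apply Lemma~\ref{lem:det}(b) at $x_1$, using (ii); the ball in that lemma lies in $B_{3R}$. We obtain
\[
0=u(x_1)-P(x_1)\ge8c_1b^2R^2-5c_1b^2R^2-2(3R)^{7/4}.
\]
This is false for large $R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:2}(b)]
Let $S:=\{\eta=\slp\}$ and $S_r:=S\setminus B_r$. Apply Proposition~\ref{prop:growth}, with exponent $m+1$, to the pairs $(r,S_r)$ for $r=2^jR$ and $j\ge0$. For large $R$, all its conclusions hold together with probability at least $1-R^{-m}$.

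On this event, suppose that $u:=u_\infty[|\eta|,S_R]$ is finite. By Proposition~\ref{prop:min} and the inequality $\zeta\le|\eta|$, it is a supersolution for $(\zeta,S_R)$ on $\ZZ^d$. If it is a supersolution for $(\zeta,S_r)$ with $r=2^jR$, then minimality gives
\[
u(x)\ge u_{B_{3r}}[\zeta,S_r](x)>b(4r^2-|x|^2)\ge0,\qquad x\in B_{2r}.
\]
Being positive on $B_{2r}$, it is also a supersolution for $(\zeta,S_{2r})$. By induction, $u(0)>4b(2^jR)^2$ for every $j$. This is a contradiction, so $u\equiv\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:2}(c)]
Let $x_0$ hold an active particle. Choose $R\ge|x_0|\vee2$ for which (b) holds with $m=1$. Fix a nearest-neighbor path in $B_R$ that starts and ends at $x_0$ and visits every site of $B_R$. Let $U(x)$ be its number of departures from $x$. Let $E$ be the event that, at every $x$, the first $U(x)$ jump instructions follow this path and $\sigma_x(k)=0$ for all $k<U(x)$. Then $\PP[E]>0$, and $E$ is independent of the stacks shifted by $U$.

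On $E$, topple the sites of the path in order. Each of them violates \eqref{eq:main} when it is toppled. Indeed, its count is at least $1$ and its threshold is $0$, except on the first visit to a site of $S$, when the count is $2$ and the threshold is $1$. Hence $u:=u_\infty[|\eta|,S]\ge U$.

The path is closed, so $\F U=0$. Also $U\ge1$ on $B_R$ and $U=0$ elsewhere. If $u$ is finite, then $u-U$ is therefore a supersolution for $(|\eta|,S_R)$ on $\ZZ^d$ with the shifted stacks. By (b), such a supersolution exists with probability at most $1/2$. Thus $\eta$ explodes with probability at least $\PP[E]/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
Choose an integer $k$ with $\EE[|\eta(0)|\wedge k]>\rho_c$. Almost surely, $\zeta:=|\eta|\wedge k$ has density greater than $\rho_c$. Waking or adding a particle preserves the inequality $|\eta|\ge\zeta$. So part (b) follows from Theorem~\ref{thm:2}(c).

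Under the assumption of (a), $\eta$ almost surely contains an active particle. By Theorem~\ref{thm:2}(c), it explodes with positive probability. The pair consisting of $\eta$ and the stacks is ergodic, since it is the product of an ergodic field and an i.i.d.\ field. Explosion is a translation-invariant event, so it has probability one.
\end{proof}

\section{Concluding Discussion}\label{sec:discussion}
Above $\rho_c$, no ergodic arrangement of sleeping particles is safe from a local disturbance. The arrangement affects the chance that a large ball is woken at the start, and Example~\ref{ex:sleep} shows that this chance can be less than one. Once such a ball is awake, Proposition~\ref{prop:growth} applies wherever the remaining sleeping particles are placed.

\subsection{Extensions to biased walks}
The symmetry of the jumps enters through the Laplacian. It dictates the scale $L^2$ of the odometer, the radial profile in Proposition~\ref{prop:qual}, and the corner estimate in Lemma~\ref{lem:det}(b). Minimality and gluing do not use it. A version for biased walks would need other test functions, and we have not proved one.

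\subsection{Other future directions}
Two further questions remain open here. First, our proof needs a strict gap above $\rho_c$, and it does not decide which sleeping configurations of density exactly $\rho_c$ are explosive. Second, the odometer does not record time. It would be interesting to know whether the set of awakened sites grows linearly in time and has a limit shape.

\appendix
\section{Auxiliary Technical Results}\label{sec:app}

\begin{proof}[Proof of the statement in Remark~\ref{rem:sitewise}]
In the site-wise construction \cite{RS,Rolla}, each site has an i.i.d.\ list of instructions. Each instruction is a sleep instruction with probability $\lambda/(1+\lambda)$, and a uniform jump otherwise. Let $Y_x(k)$ be the target of the $k$-th jump. Let $\sigma_x(k)$ indicate that a sleep instruction occurs after exactly $k$ jumps. These variables have the law stated in Section~\ref{sec:intro}.

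Each toppling in Proposition~\ref{prop:min} executes the instructions at a site up to and including the next jump. This is legal. Either the site has at least two particles, so sleep instructions have no effect, or it has one active particle and the next instruction is a jump. When the procedure ends, each active particle in $V$ is alone and its next instruction puts it to sleep. By the abelian property, every legal stabilization of $V$ has the same jump counts.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:noise}]
Let $G(z,y)$ be the expected number of visits to $y$ by simple random walk started at $z$ and killed on leaving $V$. Considering the first coordinate of the walk gives $G(z,z)\le CL$ and $\sum_yG(z,y)\le CL^2$. Also $G(z,y)=G(y,z)\le G(z,z)$.

For (a), put $M_n(z):=-\sum_{y\in V}G(z,y)(\F w_n-\Delta w_n)(y)$. Then $\Delta M_n=\F w_n-\Delta w_n$ on $V$. A toppling at $x$ with instruction $Y$ changes $M_n(z)$ by
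\[
\frac1{2d}\sum_{y\sim x}G(z,y)-G(z,Y).
\]
This increment is conditionally centered. It lies in an interval of length $2\alpha(x)$, where $\alpha(x):=\max_{y\sim x}|G(z,y)-G(z,x)|$. Summation by parts gives
\[
\sum_x\alpha(x)^2\le\sum_x\sum_{y\sim x}\big(G(z,y)-G(z,x)\big)^2=4d\,G(z,z)\le CL.
\]
By Hoeffding's lemma, $\exp\big(\theta M_n(z)-\frac{\theta^2}2\sum_xw_n(x)\alpha(x)^2\big)$ is a supermartingale for every $\theta\in\RR$. If $\max w_n\le L^{9/4}$, the sum in the exponent is at most $CL^{13/4}$. By the maximal inequality, the probability that $|M_n(z)|>L^{7/4}$ for some such $n$ is at most $2\exp(-cL^{1/4})$. Sum over $z\in V$.

For (b), put $N(z):=-\sum_{y\in V}G(z,y)(\eta^\rho(y)-\rho)$. Since $\sum_yG(z,y)^2\le CL^3$, Hoeffding's inequality gives $\PP[|N(z)|>L^{7/4}]\le2\exp(-cL^{1/2})$. Sum over $z\in V$ again.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:density}]
Let $k\ge1$ be a bound for $\zeta$. Let $\Pi:=I+\Delta/2$ be the transition operator of the lazy walk, and put
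\[
n:=\lfloor\theta R^2/k\rfloor,\qquad N:=-\frac12\sum_{i=0}^{n-1}\Pi^i\zeta.
\]
Then $|N|\le\theta R^2$ and $\zeta-\Delta N=\Pi^n\zeta$. It remains to show that $\Pi^n\zeta(x_R)\to\rho$ for any choice of $x_R\in B_R$. Passing to a subsequence, we may assume that $x_R/R\to\xi$.

The local central limit theorem \cite[Chapter 2]{LawL} gives $R^d\Pi^n(x_R,y)=g(y/R-\xi)+o(1)$ uniformly in $y$, for a Gaussian density $g$. The measures $R^{-d}\sum_y\zeta(y)\delta_{y/R}$ converge vaguely to $\rho$ times Lebesgue measure. Finally, $\zeta$ is bounded, and the mass of $\Pi^n(x_R,\cdot)$ outside $B_{TR}$ tends to zero as $T\to\infty$, uniformly in $R$. These three facts give the claim.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:det}]
Simple random walk started in a ball of radius $r$ leaves it in expected time at most $(r+1)^2$.

For (a), let $v\ge0$ be harmonic on $B_{2r}(x)$ and equal to $u$ on its boundary. Optional stopping gives $|u-v|\le2m+2(2r+1)^2$ on $B_{2r}(x)$. The discrete Harnack inequality \cite[Chapter 6]{LawL} states that $\max_{B_r(x)}v\le Cv(x)$. Together these prove (a).

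For (b), let $\tau$ be the exit time from $B_r(x)$ of the walk $X$ started at $x$, and put $Z:=X_\tau-x$. Then $\EE\tau\le4r^2$ and $r<|Z|\le2r$. The law of $Z$ is invariant under the symmetries of the lattice, so
\[
\EE(\nabla A\cdot Z)^+=\frac12\EE|\nabla A\cdot Z|\ge\frac{\EE(\nabla A\cdot Z)^2}{4r|\nabla A|}=\frac{|\nabla A|\,\EE|Z|^2}{4rd}\ge\frac{|\nabla A|\,r}{4d}.
\]
Since $\Delta(u+M-P)\le2$ on $B_r(x)$, optional stopping gives
\[
u(x)-P(x)\ge\EE A(X_\tau)^+-2\EE\tau-2m\ge\frac{|\nabla A|\,r}{4d}-A(x)^--8r^2-2m.
\]
Substituting $r=|\nabla A|/(64d)$ proves (b).
\end{proof}

\begin{thebibliography}{99}
\bibitem{AFG} A.~Asselah, N.~Forien and A.~Gaudilli\`ere. The critical density for activated random walks is always less than 1. \emph{Ann. Probab.} 52, 2024.
\bibitem{BR} A.~Bou-Rabee. Convergence of the random Abelian sandpile. \emph{Ann. Probab.} 49, 2021.
\bibitem{BHS} M.~Brown, C.~Hoffman and H.~Son. Activated random walks on $\ZZ$ with critical particle density. Preprint, 2024.
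\bibitem{CSW} L.~A.~Caffarelli, P.~E.~Souganidis and L.~Wang. Homogenization of fully nonlinear, uniformly elliptic and parabolic partial differential equations in stationary ergodic media. \emph{Comm. Pure Appl. Math.} 58, 2005.
\bibitem{DDS} N.~Dirr, P.~W.~Dondl and M.~Scheutzow. Pinning of interfaces in random media. \emph{Interfaces Free Bound.} 13, 2011.
\bibitem{FLP} A.~Fey, L.~Levine and Y.~Peres. Growth rates and explosions in sandpiles. \emph{J. Stat. Phys.} 138, 2010.
\bibitem{For} N.~Forien. A new proof of superadditivity and of the density conjecture for activated random walks on the line. arXiv:2502.02579, 2025.
\bibitem{FHJMRR} N.~Forien, C.~Hoffman, T.~Johnson, J.~Meisel, J.~Richey and L.~T.~Rolla. Explosivity in 1-d activated random walk. arXiv:2601.03411, 2026.
\bibitem{GY} Y.~Guo and Q.~Yan. Particle systems with local interactions via hitting times and cascades on graphs. arXiv:2505.18448, 2025.
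\bibitem{HJJ} C.~Hoffman, T.~Johnson and M.~Junge. The density conjecture for activated random walk. arXiv:2406.01731, 2024.
\bibitem{HJJM} C.~Hoffman, T.~Johnson, M.~Junge and J.~Meisel. Activated random walk exhibits self-organized criticality. arXiv:2605.00207, 2026.
\bibitem{JJM} T.~Johnson, M.~Junge and J.~Meisel. Stationary activated random walk: regularity, heavy tails, and remixing. arXiv:2609.31843, 2026.
\bibitem{Kre} U.~Krengel. \emph{Ergodic Theorems}. De Gruyter, 1985.
\bibitem{LBG} G.~F.~Lawler, M.~Bramson and D.~Griffeath. Internal diffusion limited aggregation. \emph{Ann. Probab.} 20, 1992.
\bibitem{LawL} G.~F.~Lawler and V.~Limic. \emph{Random Walk: A Modern Introduction}. Cambridge University Press, 2010.
\bibitem{LevL} L.~Levine and F.~Liang. Exact sampling and fast mixing of activated random walk. \emph{Electron. J. Probab.} 29, 2024.
\bibitem{LS} L.~Levine and V.~Silvestri. Universality conjectures for activated random walk. \emph{Probab. Surv.} 21:1--27, 2024.
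\bibitem{PS} W.~Pegden and C.~K.~Smart. Convergence of the Abelian sandpile. \emph{Duke Math. J.} 162, 2013.
\bibitem{Rolla} L.~T.~Rolla. Activated random walks on $\ZZ^d$. \emph{Probab. Surv.} 17:478--544, 2020.
\bibitem{RS} L.~T.~Rolla and V.~Sidoravicius. Absorbing-state phase transition for driven-dissipative stochastic dynamics on $\ZZ$. \emph{Invent. Math.} 188, 2012.
\bibitem{RSZ} L.~T.~Rolla, V.~Sidoravicius and O.~Zindy. Universality and sharpness in activated random walks. \emph{Ann. Henri Poincar\'e} 20, 2019.
\bibitem{SiT} V.~Sidoravicius and A.~Teixeira. Absorbing-state transition for stochastic sandpiles and activated random walks. \emph{Electron. J. Probab.} 22, 2017.
\bibitem{StT} A.~Stauffer and L.~Taggi. Critical density of activated random walks on transitive graphs. \emph{Ann. Probab.} 46, 2018.
\end{thebibliography}

\end{document}
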